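# Cremer Polynomials of Every Degree Have Hyperbolic Dimension Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Shishikura showed that the Julia set of a generic quadratic Cremer polynomial has Hausdorff dimension two. We show that a polynomial of any degree which has an indifferent periodic point with Liouville rotation number has hyperbolic dimension two. In particular the Julia set of every polynomial with a Cremer cycle has Hausdorff dimension two, which answers a question of Milnor in all degrees. Nothing is assumed about the critical orbits, and the proof uses no near-parabolic renormalization.*

*AMS Subject Classification: 37F50, 37F35*

## 1. Introduction.

Let $f$ be a polynomial of degree $d\ge2$ with a periodic point of multiplier $e^{2\pi i\alpha}$, where $\alpha$ is irrational. The point is a *Siegel point* if the return map is linearizable near it, and a *Cremer point* otherwise. By Siegel's theorem ([Si]) the rotation number of a Cremer point is a *Liouville number*: for every $N$ there are infinitely many $q$ with $|e^{2\pi iq\alpha}-1|<q^{-N}$.

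M. Shishikura ([Sh]) proved that the Julia set of $e^{2\pi i\alpha}z+z^2$ has Hausdorff dimension two for a residual set of $\alpha$. In 1992 J. Milnor, discussing this family, asked whether the same holds for an arbitrary Cremer polynomial ([Mi1], Problem 7). C. McMullen ([Mc1]) showed that the dimension is less than two when $\alpha$ has bounded type, and X. Buff and A. Chéritat ([Bu-Ch]) constructed Cremer Julia sets of positive area. The result closest to ours is due to D. Cheraghi, A. DeZotti and F. Yang ([CDY]). They obtained dimension two for non-Herman rotation numbers of high type, for quadratic polynomials and for maps of the Inou–Shishikura class.

These results rely on control of a critical orbit. A priori bounds are now known for neutral quadratic polynomials ([Du-Ly]) and for polynomials of Zakeri type ([DLZ]), but no comparable control of all critical orbits is available for a general polynomial of degree three or more.

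We prove that in every degree an indifferent cycle with Liouville rotation number, whether Siegel or Cremer, forces the *hyperbolic* dimension to be two (Theorem 3.8). This is stronger than Hausdorff dimension two, since even a Julia set of positive area can have smaller hyperbolic dimension ([Av-Ly]). It implies that the dimension of the Julia set is continuous at every Cremer polynomial.

Our starting point is the idea behind K. Biswas's rigidity theorem for hedgehogs ([Bi], Proposition 3.3, whose proof he credits to a suggestion of Chéritat). A normal form of high order keeps orbits close to the rotation for a time exceeding any fixed negative power of the radius. Consequently, if $t=|e^{2\pi iq\alpha}-1|^{-1}$ is huge, then $f^q$ moves the points of a disc of radius $t^{-\epsilon}$ by only $O(1/t)$. We show that the region where $f^q$ is close to the identity has complexity polynomial in $q$, although the degree of $f^q$ is exponential. For Liouville $\alpha$, powers of $q$ are negligible compared to $t$. We deduce that a periodic external ray spirals about $t$ times through this region, and that it is accompanied by about $t^2$ univalent preimages of a fixed disc, each of size about $1/t$.

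Producing dimension from a two-dimensional array of preimages goes back to [Sh] and [Mc2]. The comparison of a map with a flow is due to Douady, and our vector field is a truncation of Buff's (see [Pe-Za]). The thickness of periodic rays is the idea underlying Yoccoz's inequality. Since rays are essential to our proof, the question for general rational maps is not settled here.

## 2. Preliminaries.

We gather the definitions and known results which will be needed. The letters $C,c$ denote positive constants which may change from line to line. They may depend on $f$ and on parameters declared fixed, but not on the iterate considered. We write $a\preceq b$ for $a\le Cb$, and $a\sim b$ if $a\preceq b\preceq a$. For a disc $D$, $\lambda D$ is the concentric disc with $\lambda$ times the radius.

**Definition 2.1 (Hyperbolic dimension) ([Sh]).** A *hyperbolic set* is a compact forward invariant set on which $|(f^n)'|>1$ for some $n$. The supremum of the Hausdorff dimensions of such sets is denoted $\dim_{\rm hyp}f$. It is at most $\dim_HJ(f)$, is unchanged by passing to an iterate, and is lower semicontinuous in $f$.

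**Theorem 2.2 ([Bi], Lemmas 3.4 and 3.5).** *Let $N\ge2$. A germ with multiplier $\lambda=e^{2\pi i\alpha}$, $\alpha$ irrational, is conjugate by a germ tangent to the identity to a germ $F(z)=\lambda z+O(z^N)$. For small $z$,*
$$|F^k(z)-\lambda^kz|\le Ck|z|^N,\qquad 0\le k\le c|z|^{1-N}.$$

In the rest of this section $f$ is monic and its filled Julia set $K$ is connected. Let $\Omega=\mathbf C-K$, let $G$ be the Green function, so that $G\circ f=dG$, and let $\delta(z)=\operatorname{dist}(z,K)$. A *closed ray* is an external ray together with its landing point.

**Theorem 2.3 ([Mi2], §§13, 18; [Go-Mi], Theorem 3.3).** *There are finitely many non-repelling cycles. Periodic rays land at repelling or parabolic points. Every repelling periodic point is the landing point of a finite, nonzero number of rays. Each component of the complement of the closed fixed rays contains at most one fixed point.*

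**Lemma 2.4.** *Fix $A\ge1$. The following hold in $\{0<G\le A\}$.*

*(a) The hyperbolic metric of $\Omega$ is comparable to $|dz|/\delta(z)$. In particular $\log\delta$ changes by $O(R)$ along a path of hyperbolic length $R$. The arc of a ray between potentials $s$ and $d^qs$ has hyperbolic length $q\log d$.*

*(b) If $G(f^n(z))\le A$, then $\delta(f^n(z))\sim|(f^n)'(z)|\delta(z)$ and $f^n$ is univalent on $D(z,c\delta(z))$.*

*(c) The discs $D(z,c\delta(z))$ and $D(z',c\delta(z'))$ are disjoint if $G(z')\ge2G(z)$, or if $z\ne z'$ and $f^n(z)=f^n(z')\in\{G\le A\}$.*

*(d) $\delta(z)\le3|f^n(z)-z|$ for all $n\ge1$.*

**Proof:** The Böttcher coordinate and Koebe's theorem give (a). The map $f:\Omega\to\Omega$ is a covering, hence a local isometry, and the injectivity radius is bounded below on $\{0<G\le A\}$. This gives (b) and the second case of (c). The rest is Harnack's inequality for $G$. ⋄

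Fix a disc $B$ centred on $J(f)$ and two univalent branches $\chi_1,\chi_2$ of some $f^{-m}$ which map $2B$ onto disjoint subsets of $B$. They are provided by a repelling periodic point outside the critical orbits, together with an orbit homoclinic to it.

**Lemma 2.5.** *Let $\phi_1,\dots,\phi_M$ be univalent inverse branches of iterates of $f$ on $B$, with $M$ large. Suppose their images are disjoint and of sufficiently small diameter, and that $|\phi_i'|\ge\eta$. Then*
$$\dim_{\rm hyp}f\ge\frac{\log(M-C)}{\log(C/\eta)}.$$

**Proof:** Fix $n$ with $f^n(\frac14B)\supset J(f)$, and discard the boundedly many images containing a critical value of $f^n$. Each remaining image meets $J(f)$, so a branch of $f^{-n}$, with derivative at least $c$, maps it into $\frac12B$. We get maps $B\to\frac12B$ with disjoint images and derivatives at least $c\eta$. Their limit set lies in a hyperbolic set, and Bowen's formula gives the bound. ⋄

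## 3. Results.

Everything will be deduced from the connected case.

**Theorem 3.1.** *Let $f$ be a polynomial with connected Julia set which has an indifferent periodic point with Liouville rotation number. Then $\dim_{\rm hyp}f=2$.*

**Proof:** Passing to an iterate and conjugating, we may assume that $f$ is monic, that the given point is $0$, that all non-repelling periodic points are fixed, and that all parabolic points have multiplier $1$. For a large integer $q$ put
$$g=f^q,\qquad X(z)=g(z)-z.$$
The following lemma is the source of our polynomial bounds.

**Lemma 3.2.** *Fix $A\ge2$.*

*(a) If $G(g(z))\le1$ and $|g'/g'(z)-1|\le1/2$ on a disc $D$ centred at $z$, then $g$ is injective on $D$ and $G\circ g\le C$ there.*

*(b) If $g$ is injective on an open set $E$ on which $G\circ g\le A$ and $|g'|\ge A^{-q}$, then*
$$\int_E\left(|g''/g'|^2+|g'''/g'|\right)dx\,dy\preceq q^3 .$$

*(c) For $\kappa\ge A^{-q}$, call a disc as in (a) a $\kappa$-disc if $|g'(z)|\ge A^{-q}$ and $\sup_D|g'/g'(z)-1|\ge\kappa$. The diameters of a $\kappa$-disc and of its image lie between $C^{-q}$ and $C$. A family of $\kappa$-discs with disjoint images under $g$ has $O(q^4\kappa^{-2})$ members.*

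**Proof:** (a) The map $g$ is injective because $\operatorname{Re}(g'/g'(z))>0$. If $D$ has radius $r$, then $g(D)$ lies between the discs about $g(z)$ of radii $\frac12r|g'(z)|$ and $\frac32r|g'(z)|$. The smaller disc cannot contain $K$: it would contain all critical values of $g$, so its preimage would be connected and mapped with degree $d^q$. Thus $r|g'(z)|\le C$.

(b) For $j<q$ the map $f^j$ is injective on $E$, and $f^j(E)$ lies in the bounded set $\{G\le A\}$. By the chain rule $|f'|\ge C^{-q}$ on $f^j(E)$, so this set is at distance at least $C^{-q}$ from the critical set $\rm Crit$ of $f$. Both $|f''/f'|^2$ and the Schwarzian derivative $|Sf|$ are $O(\operatorname{dist}(\cdot,{\rm Crit})^{-2})$, so their integrals over $f^j(E)$ are $O(q)$. The chain rules for these two expressions give
$$\|g''/g'\|_{L^2(E)}\le\sum_{j<q}\|f''/f'\|_{L^2(f^j(E))}\preceq q^{3/2},\qquad \int_E|Sg|\le\sum_{j<q}\int_{f^j(E)}|Sf|\preceq q^2 .$$
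Finally $g'''/g'=Sg+\frac32(g''/g')^2$.

(c) Put $F=g'/g'(z)$. By (a) and the chain rule $|F'|\le C^q$ on $D$, which gives the bounds on the diameters. It also gives a point $z'\in D$ with $|F(z')-1|\ge\kappa/2$ and $s=|z'-z|/r\le1-C^{-q}$. The Cauchy–Schwarz inequality applied to the Taylor series of $F$ yields
$$|F(z')-1|^2\le\frac1\pi\log\frac1{1-s^2}\int_D|F'|^2 .$$
Hence $\int_D|g''/g'|^2\succeq\kappa^2/q$. Now apply (b), with a larger $A$, to the union of the discs. ⋄

We next attach a preimage of $B$ to every point of a periodic ray. The loss is independent of the time the point takes to escape.

**Proposition 3.3.** *Let $q$ be large and let $\gamma$ be a ray fixed by $g$ whose landing point $w$ satisfies $|g'(w)-1|\le q^{-20}$. For every $z\in\gamma$ with $G(z)\le1$ there is a univalent inverse branch $\phi$ of an iterate of $f$ on $B$ with*
$$\phi(B)\subset D(z,q^C\delta(z)),\qquad|\phi'|\ge q^{-C}\delta(z).$$

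**Proof:** Choose $n$ with $1/d<G(f^n(z))\le1$. Let $(x_i)_{i\in\mathbf Z}$ be the $g$-orbit in $\gamma$ with $x_0=z$. Let $\gamma_i$ be the arc from $x_i$ to $x_{i+1}$, and $a_i$ its Euclidean length. By an *index* we mean an integer $0\le i\le n/q-2$. By Lemma 2.4, for each index there is $y_i\in\gamma_i$ with
$$a_i/q\preceq\delta(y_i)\le4a_i .$$
Applying Lemma 2.4(c) to even and odd indices separately, we obtain:

$(*)$ A disc of radius $M\eta$, $M\ge1$, contains $O(M^2)$ of the points $y_i$ at which $\delta\ge\eta$. The same holds for the points $g(y_i)$, and for the points of any one orbit in $\{0<G\le C\}$.

Put $\kappa=q^{-20}$. Call an index $i$ *regular* if $|g'/g'(x_i)-1|\le\kappa$ on $D(x_i,a_i/\kappa)$.

*Step 1: at most $q^C$ indices are irregular.* For irregular $i$, take the largest disc about $y_i$ on which $|g'/g'(y_i)-1|\le\kappa/3$. Its radius is at most $2a_i/\kappa$, and at least $c\kappa\delta(y_i)$ by Koebe's theorem. By Lemma 2.4,
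$$|g'(y_i)|\sim\delta(g(y_i))/\delta(y_i)\ge C^{-q}.$$
So this is a $(\kappa/3)$-disc, and the diameter of its image equals $\delta(g(y_i))$ up to a factor $q^C$. Sort the images into $O(q)$ classes by dyadic size. By $(*)$ each image meets at most $q^C$ others of its class. Lemma 3.2(c), applied to a maximal disjoint subfamily of each class, gives the claim.

*Step 2: if $i$ is regular, then $\mu=g'(x_i)$ satisfies $|\mu-1|\le q^{-5}$.* Suppose not. Then $|X'-(\mu-1)|\le|\mu-1|/10$ on $D(x_i,a_i/\kappa)$. Since $|X(x_i)|\le a_i$, Rouché's theorem gives a fixed point $x^*$ of $g$ within $2q^5a_i$ of $x_i$. On $D=D(x^*,a_i/(2\kappa))$ we have
$$|g(x)-x^*-\mu(x-x^*)|\le\kappa|\mu||x-x^*| .$$
If $|\mu|\le1-2\kappa$, then $g(D)\subset D$ and $x_i\in K$, which is absurd.

If $|\mu|\ge1+2\kappa$, then $(g|D)^{-1}$ contracts $D$ into itself. It sends $x_{i+1}$ to $x_i$, hence $\gamma_i$ to $\gamma_{i-1}$, and so on. Thus $w=x^*$, contradicting the hypothesis on $g'(w)$.

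In the remaining case the points $g^j(y_i)$, $0\le j\le1/\kappa$, stay in $D(x^*,Cq^5a_i)$, and $|(g^j)'(y_i)|\sim1$. By Lemmas 3.2(a) and 2.4(b), $\delta\succeq a_i/q$ at all of them. Then $(*)$ gives $q^{20}\preceq q^{12}$, which is false for large $q$.

*Step 3: an almost invariant form.* Let $i$ be regular and put $D_i=D(x_i,q^2a_i)$. By Step 2, $|X'|\le2q^{-5}$ on $D_i$, while $|X(y_i)|\succeq a_i/q$ by Lemma 2.4(d). Hence
$$X=X(x_i)(1+O(q^{-2})),\qquad a_i/q\preceq|X|\le2a_i\qquad\text{on }D_i. \tag{1}$$
The map $g$ is injective on the union of the $D_i$. Indeed, if points of $D_i$ and $D_j$ have the same image and $a_j\le a_i$, they are within $4a_i$ of each other, so both lie in $D(x_i,a_i/\kappa)$. If $D_i$ meets $D_j$, then $a_i\preceq qa_j$ by (1). So by $(*)$ no point lies in more than $q^C$ of these discs. Lemma 3.2 now gives
$$\sum_{i\ \rm regular}s_i\le q^C,\qquad\text{where } s_i=\int_{D_i}(|g''|^2+|g'''|).$$

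Define
$$\omega(x)=\frac1{g(x)-x}-\frac1{g^2(x)-x},\qquad\Theta=\frac{g'\cdot(\omega\circ g)}{\omega}.$$
By (1), $2X(x_i)\omega=1+O(q^{-2})$ on $\frac12D_i$, and so $\Theta=1+O(q^{-2})$ on $\frac14D_i$. Write $g[u,v]$ for the difference quotient of $g$, and put $u=g(x)$, $v=g^2(x)$. Then
$$\Theta(x)=\frac{g'(x)\,g[u,v]}{g[x,u]\,g[x,v]} .$$
In the Taylor expansions about $x$ the first order terms of the numerator and denominator agree. Therefore on $\frac14D_i$
$$|\Theta-1|\preceq a_i^2\sup_{\frac12D_i}(|g''|^2+|g'''|)\preceq s_i ,$$
by the mean value inequality. Cauchy's estimates give, on $\frac18D_i$,
$$|(\log\omega)'|+|(\log(\omega\circ g))'|\preceq1/a_i,\qquad|(\log\Theta)'|\preceq s_i/a_i. \tag{2}$$

*Step 4: choice of a nearby orbit.* Call a time $j\in[0,n)$ *single* if it lies in no interval $[qi,qi+q)$ with $i$ regular. For regular $i$ put $b_i=s_i$ if both $i-1$ and $i+1$ are regular indices, and $b_i=s_i+1$ otherwise. The number of single times and the sum of the $b_i$ are at most $q^C$.

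Fix $p\in B\cap\Omega$, and let $\ell\sim\log q$ be an integer to be chosen. For a word $\iota\in\{1,2\}^\ell$, let $\chi_\iota$ be the corresponding composition of $\chi_1,\chi_2$. Since $G(\chi_\iota(p))=d^{-m\ell}G(p)$, a path in $\{0<G\le C\}$ of hyperbolic length $O(\ell)$ joins $f^n(z)$ to $\chi_\iota(p)$. Lift it by $f^n$ starting at $z$, call the endpoint $v_\iota$, and put $v_{\iota,j}=f^j(v_\iota)$.

For each $j\le n$ the $2^\ell$ discs $D(v_{\iota,j},c\delta(v_{\iota,j}))$ are disjoint by Lemma 2.4(c), and their radii agree up to a factor $e^{O(\ell)}$. For any critical point $c_0$ it follows that
$$\sum_\iota\frac{\delta(v_{\iota,j})^2}{|v_{\iota,j}-c_0|^2}\preceq\ell .$$
Indeed, the terms smaller than $2^{-\ell}$ contribute at most $1$. Since $c_0\in K$, the others are bounded by a constant times the integral of $|x-c_0|^{-2}$ over an annulus whose radii have ratio $e^{O(\ell)}$.

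For regular $i$ we have $\delta\le6a_i$ on $D_i$, by (1) and Lemma 2.4(d). Hence all $v_{\iota,qi}$ lie in $D(x_i,C\ell a_i)$, and comparing areas gives $\sum_\iota\delta(v_{\iota,qi})^2\preceq\ell^2a_i^2$.

By the Cauchy–Schwarz inequality, the average over $\iota$ of
$$\Sigma_\iota=\sum_{j\ \rm single}\frac{\delta(v_{\iota,j})}{\operatorname{dist}(v_{\iota,j},{\rm Crit})}+\sum_{i\ \rm regular}b_i\frac{\delta(v_{\iota,qi})}{a_i}$$
is at most $q^C\ell\,2^{-\ell/2}$. We choose $\ell\sim\log q$ and $\iota$ so that $\Sigma_\iota\le1/q$, and write $v_j=v_{\iota,j}$.

*Step 5: distortion.* Let $L$ be a large constant and $V=D(v_0,L\delta(v_0))$. Consider the single times, the times $qi$ with $i$ regular, and the time $n$. We show by induction that at each such time $j$ there is a branch of $\log(f^j)'$ on $V$ with oscillation at most $1$.

At each earlier such time $k$, the induction hypothesis and Lemma 2.4(b) give $f^k(V)\subset D(v_k,CL\delta(v_k))$. If $k$ is single, then $\log f'$ is defined on this disc and oscillates by $O(L\delta(v_k)/\operatorname{dist}(v_k,{\rm Crit}))$. If $k=qi$ with $i$ regular, the disc lies in $\frac18D_i$. Along a run $i_1,\dots,i_2$ of consecutive regular indices we have
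$$\prod_{i=i_1}^{i_2}g'\circ g^i=\frac{\omega\circ g^{i_1}}{\omega\circ g^{i_2+1}}\prod_{i=i_1}^{i_2}\Theta\circ g^i .$$
Apply (2) to every maximal run before time $j$. If the last run is cut short by $j$, its denominator contributes only $O(q^{-2})$ to the oscillation. The total is $O(L\Sigma_\iota+q^{-2})$, which is less than $1$ for large $q$. This completes the induction.

Thus $f^n$ is univalent on $V$, and its image contains $D(v_n,cL\delta(v_n))$. By Koebe's theorem and Lemma 2.4(b), this disc contains $\chi_\iota(B)$ if $L$ is large. The branch $\phi=(f^n|V)^{-1}\circ\chi_\iota$ has image in $V$ and satisfies $|\phi'|\sim\delta(v_0)$. Since $v_0$ is joined to $z$ by a path of hyperbolic length $O(\log q)$, the Proposition follows from Lemma 2.4(a). ⋄

It remains to find a ray which spirals densely. Let $\epsilon_0\le1/100$ be a small constant, to be fixed in Lemma 3.5. From now on we consider only large $q$ with $|X'(0)|<\epsilon_0/2$. Let $\varrho(z)$ be the distance from $z$ to $\{|X'|\ge\epsilon_0\}$, and let $Y=Y_q$ be the component containing $0$ of
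$$\{z:\ 100|X(z)|<\epsilon_0\varrho(z)\}.$$
The components of $\{|X'|<\epsilon_0\}$ are simply connected, and $\log|X|-\log\varrho$ is subharmonic on them, so $Y$ is simply connected. Also $|g'|\to\infty$ uniformly on each set $\{G\ge s\}$, $s>0$. Hence
$$\sup\{G(z):|X'(z)|\le\epsilon_0\}\to0\qquad\text{as }q\to\infty. \tag{3}$$

**Lemma 3.4.** *The boundary of $Y$ is covered by $O(q^5)$ discs $D(z_i,|X(z_i)|)$ with $z_i\in\partial Y$.*

**Proof:** Let $z\in\partial Y$, so that $100|X(z)|=\epsilon_0\varrho(z)$. If both sides vanished, then $|X'(z)|\ge\epsilon_0$ and no point near $z$ could lie in $Y$. So $D=D(z,\varrho(z))$ is a genuine disc.

Suppose $|X'-X'(z)|\le\epsilon_0/10$ on $D$. Then $|X'(z)|\ge0.9\epsilon_0$, so on the circle bounding $\frac12D$ we have $100|X|\ge39\epsilon_0\varrho(z)>\epsilon_0\varrho$. This circle misses $Y$, whence $0\in D$ and $|X'(0)|\ge0.8\epsilon_0$, a contradiction.

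Thus, using (3), $D$ is an $(\epsilon_0/20)$-disc, and $g(D)\subset2D$. By Lemma 3.2(c) the values of $\varrho$ on $\partial Y$ fall into $O(q)$ dyadic ranges $[r,2r)$, and an $8r$-separated set of boundary points in one range has $O(q^4)$ elements. The boundary points in that range are therefore covered by $O(q^4)$ discs of radius $\epsilon_0r/100$ centred at such points. ⋄

**Lemma 3.5.** *If $\epsilon_0$ is small enough, there is $k_0$ such that for all large $q$ every fixed point $w\ne0$ of $g$ in $Y$ is repelling and is the landing point of at most $k_0$ rays.*

**Proof:** Let $\Gamma$ be either the union of the closed fixed rays, or the union of the closed rays landing on a given repelling cycle. We claim that for large $q$, depending on $\Gamma$,
$$f^j(Y)\cap\Gamma=\emptyset,\qquad0\le j\le q. \tag{4}$$
Otherwise there is $y\in Y$ with $y'=g(y)\in\Gamma$. Both $y'$ and $g(y')$ lie in $D(y,\varrho(y))$, hence in the component $\Lambda$ of $\{|X'|<\epsilon_0\}$ containing $0$. By (3), the whole orbit from $y'$ to $g(y')$ is close to the landing points of $\Gamma$. If it follows a repelling cycle, then $|g'(y')|$ is large, a contradiction.

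Suppose instead that it is near a parabolic point $p$, where $f(z)=z+a(z-p)^{\nu+1}+\dots$ with $a\ne0$. Fix a small $s>0$ and put $r=(s/q)^{1/\nu}$. For $|z-p|\le2r$, summing along the orbit gives
$$X(z)=qa(z-p)^{\nu+1}(1+O(s)+o(1)).$$
So $|X'|\ge cs$ on the circle $|z-p|=r$. If $\epsilon_0<cs$, then $\Lambda$ lies outside this circle and $|y'-p|>r$. The ray approaches $p$ in a repelling direction, so on it, near $p$, we have $|f(z)-p|\ge|z-p|$ and $\log|f'(z)|\ge c|z-p|^\nu$. Hence $|g'(y')|\ge1+cs$, again a contradiction for small $\epsilon_0$. There are finitely many parabolic points, so one choice of $\epsilon_0$ proves (4) for every $\Gamma$.

By (4) for the fixed rays and Theorem 2.3, $0$ is the only non-repelling periodic point in $Y$.

Suppose now that $w_n\in Y_{q_n}$ is fixed by $f^{q_n}$ and receives $k_n\ge2$ rays, with $k_n\to\infty$. Then $q_n\to\infty$. The rays at each point of the cycle of $w_n$ divide the plane into $k_n$ sectors. Among all these sectors which omit $0$, let $S_n$ have the least angular width. This width is at most $1/(k_n-1)$. The sector $S_n$ contains a critical value of $f$. Otherwise it would pull back univalently to a sector at the preceding point of the cycle, which would be $d$ times narrower and would also omit $0$.

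Passing to a subsequence, all $S_n$ contain the same critical value. Apply (4) to the cycle of $w_1$. Each $f^j(Y_{q_n})$ is connected and contains $0$, so for large $n$ the vertex of $S_n$ lies outside $\overline{S_1}$. Rays do not cross, so $\partial S_n$ misses $S_1$. Since $S_1$ meets $S_n$, we get $S_1\subset S_n$. This is impossible, as the widths tend to $0$. ⋄

Enlarge the discs of Lemma 3.4 by factors at most $1.1$ so that their boundaries are in general position. Their closures contain no zero of $X$ and have connected union. Let $U\subset Y$ be the complementary component containing $0$. It is a Jordan domain bounded by circular arcs, and
$$\int_{\partial U}|dz|/|X|\preceq q^5 .$$
Consider the polynomial vector field
$$\xi=X(1-X'/2).$$
For $z\in\overline Y$ we have $|\xi-X(z)|\le0.11|X(z)|$ on $D(z,10|X(z)|)$. Hence the flow $\varphi^s$ of $\xi$ is defined on $\overline Y$ for complex times $|s|\le3$. Moreover, any two points of one closed covering disc are related by such a $\varphi^s$.

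The zeros $a$ of $\xi$ in $U$ are those of $X$, and they are simple by Lemma 3.5. Put $\tau_a=2\pi i/\xi'(a)$. Near $a$ the field has a linearizing map $\psi_a$, with
$$\psi_a(0)=a,\qquad\xi'(a)\,u\,\psi_a'(u)=\xi(\psi_a(u)).$$
Rescale $u$ so that the unit disc is the largest disc about $0$ to which $\psi_a$ extends with values in $U$. The flow extends $\psi_a$ beyond the closed disc, and after a rotation $\psi_a(1)\in\partial U$. The map $\psi_a$ is injective on the closed disc. Indeed, $\psi_a(u)=\psi_a(u')$ implies $\psi_a(su)=\psi_a(su')$ for $0<s\le1$, by uniqueness for differential equations. Set
$$\Phi_a(\zeta)=\psi_a(e^{2\pi i\zeta/\tau_a}),\qquad\operatorname{Im}(\zeta/\tau_a)\ge0,$$
so that $\Phi_a'=\xi\circ\Phi_a$.

Suppose $\operatorname{Re}\tau_a\ne0$. Then every vertical line $\operatorname{Re}\zeta=x$ has one end in this half-plane, and we continue $\Phi_a$ along the line by the flow. Call $x$ *good* for $a$ if the resulting trajectory stays in $U$ for all time, and *bad* if it reaches $\partial U$. The multiples of $\operatorname{Re}\tau_a$ are bad.

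**Lemma 3.6.** *Let $H=Cq^5$ with $C$ large enough.*

*(a) $\sum_a|\operatorname{Im}\tau_a|\le H$. Also $|\operatorname{Im}\int dz/\xi|\le H$ along any simple arc in $U$ which avoids the zeros and has both ends on $\partial U$.*

*(b) Modulo $\operatorname{Re}\tau_a$, the bad values for $a$ are covered by $O(q^5)$ intervals of length $6$.*

**Proof:** (a) Integrating $X'/X$ and $1/\xi$ over $\partial U$, we see that the number of zeros and $|\sum\tau_a|$ are both $O(q^5)$. The multiplier $\mu=g'(a)$ is close to $1$ and satisfies $|\mu|\ge1$, so
$$\operatorname{Im}\tau_a=2\pi\operatorname{Re}\Big(\frac1{\mu-1}+\frac1{3-\mu}\Big)\ge-\pi .$$
This gives the first bound. For the second, close up the arc along $\partial U$ and use the residue theorem.

(b) Suppose two bad lines first reach $\partial U$ at parameters $\zeta,\zeta'$, in the same closed covering disc. The two exit points are related by some $\varphi^s$ with $|s|\le3$. This relation persists as we follow both trajectories back towards $a$. Since $\psi_a$ is injective, $\zeta'-\zeta-s\in\tau_a\mathbf Z$. ⋄

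Now fix $0<\epsilon<1/10$ and put
$$t=1/|X'(0)|,\qquad W=t^{1-\epsilon}.$$
As the rotation number is Liouville, we can let $q\to\infty$ along a sequence with $\log t/\log q\to\infty$.

**Proposition 3.7.** *For large $q$ in this sequence there are a fixed point $w\ne0$ of $g$ in $U$ with $|g'(w)-1|\preceq1/W$, and a number $\sigma$ with $t^{-1-2\epsilon}\le\sigma\preceq1/W$, such that the following holds. For $10H\le P\le W/100$, the rays landing at $w$ contain at least $c(W/P)^2$ points $z$, at mutual distances at least $cP\sigma$, which satisfy*
$$g^k(z)\in U,\qquad|g^k(z)-z|\sim\sigma,\qquad1\le k\le k_0 .$$

**Proof:** *Step 1: the size of $\psi_0$.* Put $r=t^{-\epsilon}$ and apply Theorem 2.2 with $(N-1)\epsilon>2$. Then $qr^{N-1}=o(1/t)$. Returning to the original coordinate, we obtain
$$X(z)=X'(0)z(1+o(1)),\qquad|z|\le3r .$$
So $X'=O(1/t)$ on $D(0,2r)$, and $D(0,3r/2)\subset Y$. A covering disc meeting $D(0,r)$ would have radius $O(r/t)$, so its centre would lie in $Y$. Hence $D(0,r)\subset U$. On this disc the linearizing coordinate is
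$$z\exp\int_0^z\Big(\frac{\xi'(0)}{\xi(x)}-\frac1x\Big)dx=z(1+o(1)).$$
Its inverse is defined on $D(0,r/4)$, and therefore $|\psi_0'(0)|\ge r/4$.

*Step 2: a wide strip.* We have $|\tau_0|\sim t$ and $|\operatorname{Im}\tau_0|\le H$. We assume $\operatorname{Re}\tau_0>0$, the other case being symmetric. The mean of $\log|\Phi_0'|$ over the segment $[0,\tau_0]$ is
$$\log|\xi'(0)\psi_0'(0)|\ge-(1+\epsilon)\log t-C,$$
while $|\Phi_0'|\le C$ there. By Lemma 3.6(b), the points of the segment whose real part is within $W$ of a bad value form a proportion $O(q^5W/t)=o(1)$ of it. So there is $\zeta_0\in[0,\tau_0]$, with real part $x_0$, such that $I=(x_0-W,x_0+W)$ consists of good values and
$$\sigma:=|\Phi_0'(\zeta_0)|\ge t^{-1-2\epsilon}.$$
In particular $I\subset(0,\operatorname{Re}\tau_0)$. The flow extends $\Phi_0$ to a holomorphic map from the strip $I+i\mathbf R$ to $U$. This map is univalent, as one sees by flowing upwards. Koebe's theorem gives $\sigma\preceq1/W$.

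*Step 3: the other end of the strip.* The image has finite area, so $\Phi_0'(x_0+iy)\to0$ as $y\to-\infty$. Hence $\Phi_0(x_0+iy)$ converges to a zero $w\in U$ of $\xi$. In the linearizing coordinate at $w$, this convergence means that $T=-\operatorname{Re}\tau_w$ is positive. So $w\ne0$.

Both $\Phi_0$ and $\Phi_w$ solve $\Phi'=\xi\circ\Phi$. Thus for some $\beta$ we have $\Phi_0(\zeta)=\Phi_w(\zeta+\beta)$ on the part of the strip where the right side is defined. The interval $I+\operatorname{Re}\beta$ is good for $w$. Changing $\beta$ by a multiple of $\tau_w$, we may assume it lies in $(0,T)$. Hence $T\ge2W$ and $|g'(w)-1|\sim1/|\tau_w|\preceq1/W$.

For large $y$, take the image under $\Phi_0$ of the polygonal path
$$0,\quad iy,\quad x_0+iy,\quad x_0-iy,$$
followed by the image under $\Phi_w$ of the path
$$x_0+\beta-iy,\quad i(\operatorname{Im}\beta-y),\quad0 .$$
The three vertical pieces lie on distinct trajectories in $U$. The horizontal pieces are short arcs near $0$ and $w$, which meet the vertical ones only at their ends. So this is a simple arc with ends on $\partial U$. The imaginary part of $\int dz/\xi$ along it is $-\operatorname{Im}\beta$. Lemma 3.6(a) gives $|\operatorname{Im}\beta|\le H$.

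*Step 4: the spiral.* For $\zeta$ with $0\le\operatorname{Re}\zeta\le T$ and $\operatorname{Im}\zeta\le-4H$, let $R$ be the larger of $H$ and the distance from $\operatorname{Re}\zeta$ to the bad values for $w$. Then $\Phi_w$, extended to the good strips, maps $D(\zeta,R)$ univalently into $U$.

Put $z=\Phi_w(\zeta)$. By Koebe's theorem $|X|\sim|\xi|\sim|\xi(z)|$ on $D(z,cR|\xi(z)|)$. By Cauchy's estimates $X'=O(1/R)$ and $XX''=O(1/R^2)$ at $z$, so $\xi'=X'+O(R^{-2})$ there. Also $\Phi_w'''=O(|\xi(z)|R^{-2})$ on $D(\zeta,1)$. Therefore
$$\Phi_w(\zeta+1)=z+\xi(z)\big(1+\xi'(z)/2+O(R^{-2})\big)=g(z)+O(|\xi(z)|R^{-2}),$$
that is,
$$g(\Phi_w(\zeta))=\Phi_w(\zeta+1+O(R^{-2})). \tag{5}$$

Take a point on a ray landing at $w$, so close to $w$ that it has a lift $\zeta$ with $0\le\operatorname{Re}\zeta\le T$ and $\operatorname{Im}\zeta<-W$. Lift its $g$-orbit using (5). Whenever the real part exceeds $T$, add $\tau_w$ and continue.

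As long as its height is below $-5H$, the lifted orbit sweeps across $0\le\operatorname{Re}\zeta\le T$ with steps close to $1$. By Lemma 3.6(b), the errors in one sweep add up to
$$O\Big(q^5\sum_{j\ge0}\max(H,j)^{-2}\Big)=O(1).$$
So the heights of consecutive sweeps differ by at most $2H$. The orbit tends to infinity, so the height must eventually exceed $-5H$. Consequently every point of the square
$$Q=\{\,|\operatorname{Re}(\zeta-\zeta_0-\beta)|\le W/8,\ \ -W/2\le\operatorname{Im}\zeta\le-W/4\,\}$$
is within $3H$ of the lifted orbit.

Since $|\operatorname{Im}(\zeta_0+\beta)|\le2H$, the $4H$-neighbourhood of $Q$ lies in $D(\zeta_0+\beta,3W/4)$. By Koebe's theorem, $\Phi_w=\Phi_0(\cdot-\beta)$ multiplies distances in this neighbourhood by a factor comparable to $\sigma$. Choose one orbit point near each point of a grid of mesh $P$ in $Q$. These points lie on rays landing at $w$, and (5) gives the assertions about their next $k_0$ iterates. ⋄

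**Proof of Theorem 3.1.** Let $z$ be one of the points of Proposition 3.7. By Lemma 3.5 its ray is fixed by $g^k$ for some $k\le k_0$. The arc from $z$ to $g^k(z)$ has hyperbolic length $O(q)$ and leaves $D(z,c\sigma)$. By Lemma 2.4 it contains a point $y$ with
$$|y-z|\preceq\sigma,\qquad\sigma/q\preceq\delta(y)\preceq\sigma,$$
and $G(y)\le1$ by (3).

For large $q$ we have $|(g^k)'(w)-1|\le C/W\le(kq)^{-20}$. Proposition 3.3, applied with $kq$ in place of $q$, gives a branch $\phi$ on $B$ with
$$\phi(B)\subset D(z,q^C\sigma),\qquad|\phi'|\ge q^{-C}\sigma .$$
If $P$ is a sufficiently large fixed power of $q$, these images are disjoint. There are at least $q^{-C}W^2$ of them, and their diameters tend to $0$. Since $\log q=o(\log t)$, Lemma 2.5 gives in the limit
$$\dim_{\rm hyp}f\ge\frac{2-2\epsilon}{1+2\epsilon}.$$
Letting $\epsilon\to0$ finishes the proof. ⋄

The connectedness assumption can be removed.

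**Theorem 3.8.** *Let $f$ be a polynomial, or a polynomial-like map, of degree at least two. If $f$ has an indifferent periodic point with Liouville rotation number, then $\dim_{\rm hyp}f=2$.*

**Proof:** By the straightening theorem ([Do-Hu]), a polynomial-like map is quasiconformally conjugate to a polynomial near its filled Julia set. The conjugacy preserves indifferent multipliers, by Naishul's theorem on their topological invariance ([Na]), and it takes hyperbolic sets to hyperbolic sets. A $\mathcal K$-quasiconformal map $h$ satisfies, for compact sets $E$ ([As]),
$$\frac1{\dim_Hh(E)}-\frac12\le\mathcal K\Big(\frac1{\dim_HE}-\frac12\Big).$$
So straightening preserves both the hypothesis and the conclusion, and we may assume that $f$ is a polynomial fixing the given point.

For a regular value $s>0$ of the Green function, let $V_s$ be the component of $\{G<s\}$ containing this point. Then $f:V_{s/d}\to V_s$ is a proper map of Jordan domains, with $\overline{V_{s/d}}\subset V_s$. Its degree is at least two, since otherwise the fixed point would be repelling by the Schwarz lemma. For small $s$ all its critical points lie in the forward invariant set $\bigcap_sV_s$, so its Julia set is connected. Straighten it and apply Theorem 3.1. ⋄

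This answers Milnor's question in every degree.

**Theorem 3.9.** *The Julia set of a polynomial with a Cremer cycle has Hausdorff dimension two. If the Julia set of a polynomial has Hausdorff dimension less than two, then all its irrationally indifferent cycles are Siegel cycles with Diophantine rotation numbers.*

**Proof:** An irrational number is either Liouville or Diophantine. Theorem 3.8 applies in the first case, and Siegel's linearization theorem in the second. ⋄

**Theorem 3.10.** *Let $f$ be a polynomial as in Theorem 3.8, and let $f_n\to f$ be rational maps of the same degree. Then $\dim_HJ(f_n)\to2$.*

**Proof:** By lower semicontinuity, $\liminf\dim_HJ(f_n)\ge\liminf\dim_{\rm hyp}f_n\ge\dim_{\rm hyp}f=2$. ⋄
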